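# A short proof of the finite cyclicity of hyperbolic polycycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mourtada proved that an analytic unfolding of a monodromic hyperbolic polycycle produces a bounded number of limit cycles, of bounded multiplicity. We give a short proof, for arbitrary eigenvalue ratios. Quasi-analyticity is used only once, for a single function of one variable attached to the unperturbed field. Gronwall's inequality and an elementary maximum principle then carry the non-flatness of this function to all nearby parameters, and Rolle's theorem counts the zeros.

## 1. Introduction

Let $X_0$ be a real analytic vector field on an open subset of the plane or the sphere. A *hyperbolic polycycle* $\Gamma$ consists of distinct hyperbolic saddles $p_1,\dots,p_k$ and of orbits joining $p_j$ to $p_{j+1}$, with indices modulo $k$. It is *monodromic* if it has a return map on one side. The *multiplicity* of a limit cycle is its multiplicity as a fixed point of a Poincaré map.

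**Theorem 1.** *Let $\Gamma$ be a monodromic hyperbolic polycycle of $X_0$, and let $X_\nu$, $\nu\in(\mathbb R^q,0)$, be an analytic unfolding of $X_0$. There are an integer $Z$ and neighbourhoods $U$ of $\Gamma$ and $V$ of $0$ such that, for every $\nu\in V$, the field $X_\nu$ has at most $Z$ limit cycles in $U$, counted with multiplicity.*

This contains both assertions of Théorème 0 of Mourtada [M2]: the bound on the number of cycles and the bound on their multiplicities. There is no genericity assumption, and the return map of $X_0$ may be the identity. The proof in [M2] is written for eigenvalue ratios $-1$; here the ratios are arbitrary.

### Previous work

Roussarie [R] treated one saddle, Mourtada [M1] generic polycycles, and Gavrilov [G2] two saddles. Kaiser, Rolin and Speissegger [KRS] treated non-resonant saddles in unfoldings that preserve the linear parts.

To my knowledge, [M2] is the only proof of the general statement, and it is the source quoted in recent work [MV, L]. It constructs quasi-analytic algebras in several variables and desingularizes a derivation acting on them. It then proves division theorems in towers of extensions of these algebras and concludes with two inductions on the number of saddles.

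The recent manuscript [O] gives a uniform bound for polynomial fields of each degree. Its main theorem concerns polynomial fields and ignores multiplicities, so it does not contain Theorem 1. Its method rests on a separation theorem for asymptotic expansions in several scales, together with an implicit function calculus and an elimination procedure for such expansions.

### What is new

The theorem is Mourtada's; the proof is new. It has four steps.

1. After a resolution of the parameter space, the displacement function is a monomial in $\nu$ times a function $G(x,\nu)$, and $G(x,0)$ is not flat at $x=0$ (§3).
2. Write $G$ as $g_\nu(t)$, where $e^{-t}$ is the distance to the end of the domain of the return map. Each saddle produces at most one *break*, like that of $(a+e^{-t})^r$ at $t=\log(1/a)$. Up to $O(e^{-Nt})$, the function $g_\nu$ is piecewise elementary, and away from the breaks it is an exponential polynomial (§§4–5).
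3. It follows that flatness propagates backwards in $t$, by Gronwall's inequality near a break and by a maximum principle between breaks. Since $g_0$ is not flat, some finite jet of $g_\nu$ has a uniform exponential lower bound (§6).
4. Rolle's theorem then bounds the number of zeros (§7).

Steps 2 and 3 are the new part. They remove the need for quasi-analytic algebras in several variables, for the desingularization of the derivation, and for the division theorems.

Several ideas are borrowed. The ideal of coefficients is due to Bautin and Roussarie [R], and its principalization is used in [G1, M2]. Lemma 5 is Ilyashenko's argument [I], applied to a parameter derivative as in [EMR, M2]. Section 2 uses Shilnikov's boundary value problem [S] and Dulac's expansion of a first integral [D]. The Rolle argument of §7 follows Lemme IB1 of [M2]. All that we need from these sources is proved below.

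### Results used

Besides textbook analysis, including the analytic dependence of separatrices on parameters, we use three general theorems. None of them concerns vector fields.

**(T1) Resolution of singularities** (Hironaka; see [BM, §4]). Let $f_1,\dots,f_n$ be real analytic near $0\in\mathbb R^q$ and not all zero. There is a proper analytic map $\pi$ from a real analytic manifold onto a neighbourhood of $0$ with the following property. At every point, the ideal generated by the $f_i\circ\pi$ is generated by one monomial in suitable local coordinates.

**(T2) O-minimality of $\mathbb R_{\mathrm{an},\exp}$** [DMM]. Call a set or map *definable* if it is first-order definable in the real field with $\exp$ and the restricted analytic functions. If $S\subset\mathbb R^n\times\mathbb R^m$ is definable, the number of connected components of its fibres over $\mathbb R^n$ is uniformly bounded.

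Definable maps are closed under algebraic operations, composition, differentiation and definition by cases. With $\mathbb C=\mathbb R^2$, they include the principal logarithm and the exponential on any horizontal strip.

**(T3) Cartwright's inequality** ([C]; see [H, Chapter 2]). If $f$ is holomorphic in the unit disc and takes no value at more than $d$ points, then
$$\max_{|z|\le1/2}|f(z)|\le K_d\max_{i\le d}|f^{(i)}(0)|,$$
where $K_d$ depends only on $d$.

The letters $C,K,\kappa$ denote positive constants that may change from line to line. We write $f\asymp h$ if $f/h$ lies between two positive constants.

## 2. One saddle

Let
$$\Sigma_\eta=\{(\xi,\nu)\in\mathbb C\times\mathbb C^q:\ \operatorname{Re}\xi>1/\eta,\ |\operatorname{Im}\xi|<\eta,\ |\nu|<\eta\}.$$
We consider functions holomorphic on some $\Sigma_\eta$, and we allow $\eta$ to decrease in each estimate.

A *quasi-polynomial* is such a function $p$ that is killed by an operator
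$$Q=\prod_{l=1}^d(\partial_\xi+\alpha_l(\nu))$$
with real analytic $\alpha_l$. It is entire in $\xi$ and is $O(e^{C|\xi|})$, uniformly for small $\nu$. For fixed $\nu$ it is a linear combination of the functions $\xi^me^{-\alpha_l\xi}$ with $m<d$. We will never need to control the coefficients of this combination, so resonances play no role.

Let $\mathcal D$ be the set of functions $\phi$ such that, for every $N$, some quasi-polynomial $p$ satisfies $\phi-p=O(|e^{-N\xi}|)$.

**Lemma 2.** *$\mathcal D$ is a ring, stable under $\partial_\xi$, $\partial_{\nu_l}$ and $\xi\mapsto\xi/2$. Moreover:*

*(a) If $\phi,c_0,c_1,\ldots\in\mathcal D$, $\phi=O(|e^{-\kappa\xi}|)$, and $|c_n|\le K^{n+1}$ on a common $\Sigma_\eta$, then $\sum c_n\phi^n\in\mathcal D$.*

*(b) If $\alpha(\nu)$ is real analytic and $\partial_\xi\phi+\alpha\phi\in\mathcal D$, then $\phi\in\mathcal D$.*

*Proof.* Quasi-polynomials form a ring, since exponents add under multiplication. They are stable under $\partial_\xi$, under $\xi\mapsto\xi/2$ and under taking primitives in $\xi$. They are stable under $\partial_{\nu_l}$ because $Qp=0$ implies $Q^2\partial_{\nu_l}p=0$. With Cauchy's estimates, this gives the first assertion.

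For (a), truncate the series. For (b), multiplying $\phi$ by $e^{\alpha\xi}$ reduces us to $\alpha=0$. If $\partial_\xi\phi=p+E$ with $E=O(|e^{-N\xi}|)$, then $\phi+\int_\xi^{\xi+\infty}E$ is a primitive of $p$, hence a quasi-polynomial. ∎

Consider one saddle of $\Gamma$. Straighten its separatrices so that $\Gamma$ follows the positive half-axes and
$$\dot x=xf_1,\qquad \dot y=-yf_2,\qquad f_1,f_2>0.$$
Put $r(\nu)=(f_2/f_1)(0,0,\nu)>0$. Replace $x$ by $xe^{\psi_1(y,\nu)}$ and $y$ by $ye^{\psi_2(x,\nu)}$, where
$$y\,\partial_y\psi_1=(f_1/f_2)(0,y,\nu)-1/r,\qquad x\,\partial_x\psi_2=(f_2/f_1)(x,0,\nu)-r.$$
The new ratio $f_2/f_1$ equals $r$ on both axes. After a change of time and a homothety, the field is
$$\dot x=x,\qquad \dot y=-y\,\bigl(r(\nu)+b(x,y,\nu)\bigr),\tag{1}$$
where $b$ is divisible by $xy$ and is holomorphic for $|x|,|y|<7$ and small $\nu$.

For small $x>0$, the orbit through $(x,1)$ reaches a point $(1,D(x,\nu))$. Let $R(y,\nu)$ be the transition from $\{x=1\}$ to the section $\{y=1\}$ of the next saddle. It is analytic at the origin and $R(0,0)=0$. Since $\Gamma$ is monodromic, $\partial_yR(0,0)>0$. Put
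$$F(x,\nu)=R(D(x,\nu),\nu).$$
We write $\partial F$ for any partial derivative of $F$ in $(x,\nu)$, including $F$ itself. Let $\Omega_C=\{\xi:\operatorname{Re}\xi>C|\xi|^{1/2}\}$.

**Lemma 3.**

*(a) For small complex $\nu$ and small $x$ with $|\arg x|<2$, the function $F$ is holomorphic and*
$$F=\lambda(\nu)+c(\nu)\,x^{r(\nu)}\bigl(1+O(|x|^\sigma)\bigr).$$
*Here $\lambda$ and $c$ are real analytic, $\lambda(0)=0$, $c(0)>0$ and $0<\sigma<\min(1,r(0))$.*

*(b) Each $(\partial F)(e^{-\xi},\nu)$ belongs to $\mathcal D$.*

*(c) For large $C$, each $(\partial F)(e^{-\xi},0)$ extends holomorphically to $\Omega_C$ and is $O(e^{K\operatorname{Re}\xi})$ there. Also $-\log F(e^{-\xi},0)=r(0)\xi+O(1)$ on $\Omega_C$.*

*Proof.* For $|x|,|y|<2$, we seek the solution of (1) that starts at ordinate $y$ and reaches abscissa $x$ after complex time $\xi$. Write it as $(xe^{-(1-\theta)\xi},\,ye^{-r\theta\xi+w(\theta)})$ with $0\le\theta\le1$. The equation for $w$ is
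$$w(\theta)=-\xi\int_0^\theta b\bigl(xe^{-(1-s)\xi},\,ye^{-rs\xi+w(s)},\,\nu\bigr)\,ds.$$

Suppose $\mu:=\min(\operatorname{Re}\xi,\operatorname{Re}(r\xi))>0$ and $|w|\le1$. The first two arguments of $b$ then have modulus less than $6$, and their product is $O(e^{-\mu})$. So, on the unit ball of $C[0,1]$, the right side has norm and Lipschitz constant $O(|\xi|e^{-\mu})$. Wherever $|\xi|e^{-\mu}$ is small enough there is therefore a unique fixed point, holomorphic in all the data. Setting $u(\xi,x,y,\nu)=w(1)$, we obtain
$$u=O(|\xi|e^{-\mu}),\qquad D(e^{-\xi},\nu)=\exp\bigl(-r\xi+u(\xi,1,1,\nu)\bigr).\tag{2}$$

(a) If $|\operatorname{Im}\xi|<2$, $\operatorname{Re}\xi$ is large and $\nu$ is small, then $\mu\ge2\sigma\operatorname{Re}\xi$ for a small $\sigma>0$. Apply (2) and expand $R$.

(c) Let $\xi_0\in\Omega_C$ with $C$ large. On the polydisc $|\xi-\xi_0|\le1$, $|\nu|\le1/|\xi_0|$ we have $r(\nu)\xi=r(0)\xi_0+O(1)$. Hence $|\xi|e^{-\mu}$ is uniformly small there, and $F(e^{-\xi},\nu)$ is holomorphic and bounded. By Cauchy's estimates, its derivatives at $(\xi_0,0)$ grow at most polynomially in $|\xi_0|$, and $|\xi_0|\le(\operatorname{Re}\xi_0)^2$. Since $\partial_x=-e^\xi\partial_\xi$, the first claim follows. The second follows from (2) and $R(0,0)=0$.

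(b) We cut the orbit in the middle. Omitting $\nu$, put
$$v(\xi,x)=u(\xi,x,1)=\sum_{n\ge1}v_n(\xi)x^n,\qquad H(\xi,y)=ye^{-r\xi+u(\xi,1,y)}=\sum_{n\ge1}H_n(\xi)y^n.$$
By (2), all these coefficients are uniformly bounded on one $\Sigma_\eta$.

The orbit that leaves $\{y=1\}$ and has abscissa $x$ at time $\xi$ has ordinate $e^{-r\xi+v}$ at that time. The orbit through $(e^{-\xi},y)$ meets $\{x=1\}$ at ordinate $H$. Differentiating along orbits gives
$$\partial_\xi v+x\,\partial_xv=-b(x,e^{-r\xi+v}),\qquad \partial_\xi H+y\bigl(r+b(e^{-\xi},y)\bigr)\partial_yH=0.$$
Since $xy$ divides $b$, the function $v_n'+nv_n$ is a polynomial in $v_1,\dots,v_{n-1}$ with coefficients analytic in $(e^{-r\xi},\nu)$. Likewise, $H_n'+nrH_n$ is a linear combination of $H_1,\dots,H_{n-1}$ with coefficients analytic in $(e^{-\xi},\nu)$. By Lemma 2 and induction, all $v_n$ and $H_n$ lie in $\mathcal D$. Finally,
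$$D(e^{-2\xi})=H\bigl(\xi,\ \exp(-r\xi+v(\xi,e^{-\xi}))\bigr).$$
Lemma 2 now shows that $D(e^{-\xi})$, $F(e^{-\xi})$ and all $(\partial F)(e^{-\xi})$ lie in $\mathcal D$. ∎

## 3. The normalized displacement

Let $F_j$ and $r_j$ be the map and the ratio attached to $p_j$. Put
$$x_1=x,\qquad x_{j+1}=F_j(x_j,\nu),\qquad \delta(x,\nu)=x_{k+1}-x_1.$$
From now on $\nu$ is real and small unless stated otherwise. Fix a small $x_*>0$.

The $F_j$ are increasing. So the points $x\in(0,x_*]$ for which $x_1,\dots,x_k$ are all defined and positive form an interval $(a_1(\nu),x_*]$. For $j\le k$, let $a_j(\nu)\ge0$ be the limit of $x_j$ as $x\downarrow a_1(\nu)$. Every fixed $x\in(0,x_*]$ lies in the interval once $\nu$ is small enough, so $a_j(\nu)\to0$ as $\nu\to0$.

Suppose $U$ and $V$ are small. An orbit that enters a corner with $x_j\le0$ tends to the saddle or leaves $U$. A periodic orbit in $U$ therefore passes all the corners in turn with $x_j>0$. It closes after one turn, because the return map is increasing. Thus Theorem 1 follows from the next statement.

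**Theorem 4.** *There is an integer $Z$ such that, for every small $\nu$, the function $\delta(\cdot,\nu)$ either vanishes identically or has at most $Z$ zeros in $(a_1(\nu),x_*]$, counted with multiplicity.*

The proof does not use that the saddles are distinct. So Theorem 4 also applies to the return map of a polycycle that passes twice through a saddle.

Let $J\subset\mathbb R\{\nu\}$ be the ideal generated by the functions $\delta_m(\nu)=\partial_x^m\delta(x_*,\nu)$, $m\ge0$. These functions are analytic on one box $W$ centred at $0$. If $J=0$, then $\delta\equiv0$ and we are done.

Otherwise apply (T1) to finitely many generators of $J$. Near each point of the compact set $\pi^{-1}(0)$, the pulled-back family is an analytic unfolding of $X_0$. Since $\pi$ is proper and onto, it suffices to prove Theorem 4 for each of these unfoldings. We may therefore assume that
$$J=(\nu^\omega)\quad\text{for some }\omega\in\mathbb N^q.$$

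If $\nu\in W$, $\nu_l=0$ and $i<\omega_l$, then $\partial_{\nu_l}^i\delta(\cdot,\nu)$ has zero Taylor series at $x_*$. It therefore vanishes on all of $(a_1(\nu),x_*]$. Hence
$$G=\delta/\nu^\omega$$
is analytic on the whole domain of $\delta$. Some $\delta_m/\nu^\omega$ is a unit, so $G(\cdot,0)\not\equiv0$. It suffices to bound the number of zeros of $G(\cdot,\nu)$. Put
$$g_\nu(t)=G\bigl(a_1(\nu)+e^{-t},\nu\bigr).$$

We will use the following consequence of the chain rule. Here and below, derivatives in $\nu$ are taken at fixed $x$.
$$\text{Every }\partial_\nu^\gamma\delta\text{ is a polynomial in }x_1\text{ and finitely many }(\partial F_j)(x_j,\nu).\tag{3}$$

**Lemma 5.** *The function $g_0$ is not flat: for some $N$, it is not $O(e^{-Nt})$ as $t\to+\infty$.*

*Proof.* We have $\omega!\,g_0(t)=\partial_\nu^\omega\delta(e^{-t},0)$. A map $\xi\mapsto r\xi+O(1)$ with $r>0$ sends $\Omega_{C'}$ into $\Omega_C$ when $C'$ is large. By (3) and Lemma 3(c), $e^{-Kt}g_0(t)$ is therefore holomorphic and bounded on some $\Omega_C$.

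For large $C'$, the map $w\mapsto w+C'\sqrt w$ sends the half-plane $\operatorname{Re}w\ge1$ into $\Omega_C$. Composing, we get a bounded holomorphic function $h$ on this half-plane.

Suppose $g_0$ is flat. For each $N$, the function $e^{N(w-1)}h(w)$ has exponential type and is bounded on the real ray and on the boundary line. By the Phragmén–Lindelöf principle in the two quadrants, it is bounded. By the same principle in the half-plane, it is at most $\sup|h|$ in modulus. Letting $N\to\infty$ gives $h\equiv0$, which contradicts $G(\cdot,0)\not\equiv0$. ∎

## 4. Breaks

Regard $x_1=a_1(\nu)+e^{-t}$ and $x_2,\dots,x_k$ as functions of $t$. Put
$$s_j=x_j-a_j,\qquad \xi_j=-\log x_j.$$
The function $s_j$ decreases to $0$. Define the *break* $L_j(\nu)$ by $s_j(L_j)=a_j$, with $L_j=\infty$ if $a_j=0$. Then $L_j\to\infty$ as $\nu\to0$. Call a real pair $(\nu,t)$ *$\varepsilon$-regular* if
$$|t-L_j(\nu)|\ge\varepsilon t\qquad(j=1,\dots,k).$$

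**Lemma 6.** *The functions $s_j$ and $x_j$ extend holomorphically to a fixed half-strip $\operatorname{Re}t\ge t_0$, $|\operatorname{Im}t|<\eta$, where their arguments lie in $(-\frac12,\frac12)$. The following hold uniformly for small $\nu$.*

*(a) On the half-strip, $|s_j'/s_j|\asymp1$ and $\xi_j'=O(1)$. For real $t$, $-\log s_j\asymp t$.*

*(b) For each $\varepsilon>0$ there is $\kappa>0$ such that, at $\varepsilon$-regular pairs with $t$ large,*
$$\xi_j(t+z)=\xi_j(t)+\rho_jz+O(e^{-\kappa t})\qquad(|z|<\eta).$$
*Here $\rho_j=0$ if $t>L_j$. If $t<L_j$, then $\rho_j$ is the product of the $r_i(\nu)$ with $i<j$ and $t<L_i$.*

*Proof.* We have $s_{j+1}=F_j(a_j+s_j)-F_j(a_j)$. Hence $s_{j+1}'/s_{j+1}=E_j(s_j)\,s_j'/s_j$, where, dropping the index,
$$E(s)=\frac{sF'(a+s)}{F(a+s)-F(a)}=\frac{F'(a+s)}{\int_0^1F'(a+\theta s)\,d\theta}.$$
By Lemma 3(a) and Cauchy's estimates, $F'=crx^{r-1}(1+O(|x|^\sigma))$ and $F''/F'=O(1/|x|)$ for $|\arg x|<1$.

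Suppose $a$, $|s|$ and $|\arg s|$ are small. Then the integrand has argument in $(-\pi/4,\pi/4)$. Also
$$\tfrac12\theta(a+|s|)\le|a+\theta s|\le a+|s|,$$
and $\theta^{r-1}$ is integrable on $(0,1)$. So the numerator and denominator of the last fraction both have modulus $\asymp(a+|s|)^{r-1}$. Thus $|E|\asymp1$. The same estimates for $F$, $F'$ and $F''$ give
$$E=1+O(|s/a|)\ \text{ if }|s|\le a/2,\qquad E=r+O(|s|^\sigma+|a/s|^\sigma)\ \text{ if }a\le|s|/2.\tag{4}$$

Start from $s_1=e^{-t}$. If $|s_j'/s_j|\asymp1$ on a half-strip, then $|s_j|$ and $|\arg s_j|$ are small on a smaller half-strip. There $s_{j+1}$ is holomorphic and $|s_{j+1}'/s_{j+1}|\asymp1$. This proves the extension and the first estimate in (a).

As $\nu\to0$, $s_j(t_0)$ tends to a limit in $(0,1)$, so $-\log s_j\asymp t$. Finally,
$$\xi_j'=-\frac{s_j}{a_j+s_j}\cdot\frac{s_j'}{s_j}=\frac{s_j}{a_j+s_j}\prod_{i<j}E_i(s_i)=O(1).\tag{5}$$

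If $a_i>0$, then (a) gives $|\log(s_i(t)/a_i)|\asymp|t-L_i|$. At a regular pair, therefore, $a_i/s_i=O(e^{-\kappa t})$ if $t<L_i$, and $s_i/a_i=O(e^{-\kappa t})$ if $t>L_i$. The same bounds hold at $t+z$. Substitute (4) in (5) and integrate in $z$ to get (b). ∎

In particular $|x_j|\ge|s_j|\ge e^{-C\operatorname{Re}t}$.

**Lemma 7.** *Let $\omega',\gamma\in\mathbb N^q$ with $\omega'\le\omega$ componentwise. The function $\partial_\nu^\gamma(\delta/\nu^{\omega'})$, evaluated at $(x_1(t+z),\nu)$, is holomorphic in $|z|<\eta$ and is $O(e^{Ct})$, uniformly for small $\nu$ and large real $t$.*

*Proof.* Fix $\nu$ and $t$. For a suitable $K$, each $F_j$ is holomorphic and bounded on the polydisc of radius $2e^{-Kt}$ about $(x_j(t+z),\nu)$. It thus has Lipschitz constant $O(e^{Kt})$ on the polydisc of half that radius.

Keep $x_1(t+z)$ fixed and replace $\nu$ by a complex $\nu'$ in the polydisc of radius $\varrho=e^{-(k+2)Kt}$ about $\nu$. By induction on $j$, this moves $x_j$ by $O(e^{(j-1)Kt}\varrho)$, which is less than $e^{-Kt}$. So $\delta(x_1(t+z),\nu')$ is holomorphic and bounded in $(z,\nu')$. It is divisible by $(\nu')^\omega$, because the polydisc has a real centre and the required derivatives vanish at the real points of each hyperplane $\nu'_l=0$.

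Now suppose that $f(w)$ and $f(w)/w$ are holomorphic on a disc of radius $\varrho$, and that $|f|\le1$. Then $|f(w)/w|\le4/\varrho$ on the concentric disc of half the radius. This is clear if $|w|\ge\varrho/4$. Otherwise the given disc contains the disc of radius $\varrho/4$ about $0$, and Schwarz's lemma applies.

Apply this $|\omega'|$ times, one coordinate at a time, and then use Cauchy's estimates. The resulting bound is $O(\varrho^{-|\omega'|-|\gamma|})$. ∎

## 5. Approximation by elementary functions

Fix $\varepsilon>0$. A *germ* is a function $f(\nu,t,z)$, holomorphic in $z$, defined for real $|\nu|<\eta$, real $t>1/\eta$ and complex $|z|<\eta$. Again $\eta$ may decrease in each estimate. No continuity in $(\nu,t)$ is required.

A germ is *moderate* if it is $O(e^{Ct})$, and *small* if it is $O(e^{-\kappa t})$. We write $x_j$, $\xi_j$ and $g$ for the germs $x_j(t+z)$, $\xi_j(t+z)$ and $g_\nu(t+z)$. The functions of Lemma 7 are moderate germs.

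A *model* is a moderate germ $P$ with two properties.

- **(M1)** $P(\nu,t,z)=\Phi(\mathbf c(\nu),t,z)$, where $\Phi$ is definable and $\mathbf c$ is an arbitrary map into some $\mathbb R^n$.
- **(M2)** There are bounded real functions $\alpha_1(\nu),\dots,\alpha_d(\nu)$ such that $\prod_l(\partial_z+\alpha_l(\nu))P=0$ whenever $(\nu,t)$ is $\varepsilon$-regular.

Models form a ring. Any moderate germ that satisfies (M1) and does not depend on $z$ is a model. This includes the indicator function of any set defined by comparing $t$ with finitely many functions of $\nu$, such as the set of regular pairs. We may therefore build models separately on the pieces of a partition into such sets.

Let $\mathcal A$ be the set of germs $f$ such that, for every $N$, some model $P$ satisfies $f-P=O(e^{-Nt})$. This is a ring of moderate germs. It contains every germ that can be approximated to all orders by elements of $\mathcal A$.

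**Proposition 8.** *$g\in\mathcal A$.*

*Proof.* In Steps 1 and 2 we assume $x_j\in\mathcal A$ and drop the index $j$.

*Step 1: $p(\xi,\nu)\in\mathcal A$ for every quasi-polynomial $p$.*

Since $1/x$ is moderate, for each $M\ge1$ there is a model $\tilde x$ with $\tilde x/x=1+O(e^{-Mt})$.

On the non-regular set, use $p(-\log\tilde x,\nu)$. It satisfies (M1): the exponents of $p$ are real and bounded, $|\arg\tilde x|<1$, and we may include the exponents and coefficients of $p$ in $\mathbf c(\nu)$. Condition (M2) is vacuous on this set. The error is $O(e^{(C-M)t})$, with $C$ independent of $M$.

On the regular set, put $\ell=-\log|\tilde x(\nu,t,0)|+\rho z$, with $\rho$ as in Lemma 6(b). The slope $\rho$ is chosen from a fixed finite list of bounded functions of $\nu$, according to the position of $t$ among the breaks. Hence $e^\ell$ and all $(\partial_\xi^mp)(\ell,\nu)$ are models. By Lemma 6(b), $w=xe^\ell-1$ is a small element of $\mathcal A$. Truncating the series
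$$\xi-\ell=\sum_{m\ge1}\frac{(-w)^m}{m},\qquad p(\xi,\nu)=\sum_{m\ge0}\frac{(\partial_\xi^mp)(\ell,\nu)}{m!}\,(\xi-\ell)^m$$
gives approximations to all orders.

*Step 2: $\phi(\xi,\nu)\in\mathcal A$ for every $\phi\in\mathcal D$.*

This germ is defined because $\operatorname{Re}\xi\to\infty$ as $(\nu,t)\to(0,\infty)$, and $\operatorname{Im}\xi=O(|z|)$.

On the set where $s(t)\ge a^2$, the germ $e^{-\xi}=x=O(s(t)^{1/2})$ is small. By the definition of $\mathcal D$, $\phi(\xi,\nu)$ is approximated there to all orders by the germs of Step 1.

On the set where $s(t)<a^2$, put $\xi^0=-\log a$, which is $O(t)$. The germ
$$\xi-\xi^0=-\log(1+s/a)=O(s(t)^{1/2})$$
is small, and it lies in $\mathcal A$ by Step 1. The function $\phi$ is $O(e^{Ct})$ on a disc of fixed radius about $\xi^0$. Its Taylor coefficients at $\xi^0$ depend only on $\nu$, so they are models on this set. The Taylor polynomials give approximations to all orders.

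*Step 3: every $\partial_\nu^\gamma\delta$ lies in $\mathcal A$.*

The germ $x_1=a_1(\nu)+e^{-t-z}$ is a model. By Step 2, Lemma 3(b) and induction on $j$, all $x_j$ and all $(\partial F_j)(x_j,\nu)$ lie in $\mathcal A$. Now use (3).

*Step 4: division by $\nu^\omega$.*

We remove one factor at a time. Let $f=\nu_lh$, where $f$ and $h$ both have the form $\delta/\nu^{\omega'}$ with $\omega'\le\omega$. Suppose that all $\partial_\nu^\gamma f$ lie in $\mathcal A$. With $e_l$ the $l$-th basis vector, Leibniz's rule gives
$$\partial_\nu^\gamma h=\frac{\partial_\nu^{\gamma+e_l}f-\nu_l\,\partial_\nu^{\gamma+e_l}h}{\gamma_l+1},\qquad \partial_\nu^\gamma h=\frac{\partial_\nu^\gamma f-\gamma_l\,\partial_\nu^{\gamma-e_l}h}{\nu_l}\quad(\nu_l\neq0).$$
Given $N$, Lemma 7 provides $M$ with $e^{-Mt}\partial_\nu^{\gamma+e_l}h=O(e^{-Nt})$.

Where $|\nu_l|\le e^{-Mt}$, use the first formula and discard the term containing $\nu_l$. Where $|\nu_l|>e^{-Mt}$, use the second formula; there $1/\nu_l$ is a model. By induction on $\gamma_l$, all $\partial_\nu^\gamma h$ lie in $\mathcal A$. After $|\omega|$ such divisions we obtain $g\in\mathcal A$. ∎

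Write $\|h\|_d(t)=\max_{i\le d}|h^{(i)}(t)|$. By Lemma 7 and Cauchy's estimates, there is one exponent $C_0>0$ such that
$$g_\nu^{(i)}(t)=O(e^{C_0t})\qquad\text{for every }i.\tag{6}$$

**Corollary 9.** *The following hold for all $i\ge0$, for small $\nu$ and large $t$. The implied constants may depend on $i$, but the range of $(\nu,t)$ does not.*

*(a) For every $N$ there is $d$ such that $g_\nu^{(i)}(t)=O\bigl(\|g_\nu\|_d(t)+e^{-Nt}\bigr)$.*

*(b) For every $N$ and $\varepsilon$ there are bounded real functions $\alpha_1(\nu),\dots,\alpha_d(\nu)$ such that, at $\varepsilon$-regular pairs,*
$$\prod_l(\partial_t+\alpha_l(\nu))\,g_\nu^{(i)}=O(e^{-Nt}).$$

*Proof.* Take a model $P$ with $g-P=O(e^{-Nt})$ on $|z|<\eta$. By Cauchy's estimates,
$$g_\nu^{(i)}(t)=\partial_z^iP(\nu,t,0)+O(e^{-Nt}).\tag{7}$$
Together with (M2), this gives (b).

The level sets of a non-constant holomorphic function are discrete. So (M1) and (T2) give an integer $d$ such that each $P(\nu,t,\cdot)$ is constant or takes no value at more than $d$ points. By (T3) and Cauchy's estimates,
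$$\partial_z^iP(\nu,t,0)=O\Bigl(\max_{m\le d}|\partial_z^mP(\nu,t,0)|\Bigr).$$
Together with (7), this gives (a). ∎

## 6. Flatness propagates backwards

We consider sequences $(\nu,T)\to(0,\infty)$ and omit the sequence index. Statements are meant for all sufficiently late terms. Call $T$ *$N$-flat* if
$$g_\nu^{(i)}(T)=O(e^{-NT})\qquad\text{for every }i,$$
and *flat* if it is $N$-flat for every $N\ge1$.

**Lemma 10 (short steps).** *For every $N$ there is $\theta_N>0$ with the following property. If $T$ is flat and $T'\le T\le(1+\theta_N)T'$, then $T'$ is $N$-flat.*

*Proof.* Apply Corollary 9(a) with $N+1$, and put $Y(t)=\|g_\nu\|_d(t)+e^{-(N+1)t}$. This function is locally Lipschitz, and $|Y'|\le KY$ almost everywhere, with $K$ depending only on $N$. Take $\theta_N=1/K$. By Gronwall's inequality,
$$Y(T')\le e^{K(T-T')}Y(T)\le e^{T'}Y(T)=O(e^{-NT'}).$$
Every $g_\nu^{(i)}$ is $O(Y)$, again by Corollary 9(a). ∎

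**Lemma 11 (long steps).** *For every $N\ge1$ and $\varepsilon>0$ there is $t_{N,\varepsilon}$ with the following property. Suppose that $B$ is $N$-flat, that $t_{N,\varepsilon}\le A\le B$, and that $(\nu,t)$ is $\varepsilon$-regular for all $t\in[A,B]$. Then, for every $i$,*
$$g_\nu^{(i)}(t)=O\bigl(e^{C_0A-(N-1)(t-A)}\bigr)\qquad\text{uniformly for }t\in[A,B].$$

*Proof.* Let $h$ be a smooth real function on $[A,B]$, and let $\gamma\ne0$ be real. At an interior maximum of $|h|$ we have $h'=0$. Hence
$$\max|h|\le|h(A)|+|h(B)|+|\gamma|^{-1}\max|h'+\gamma h|.$$
Iterating this inequality gives, for real numbers with $|\gamma_1|,\dots,|\gamma_d|\asymp1$,
$$\max|h|\le K\Bigl(\|h\|_d(A)+\|h\|_d(B)+\max\Bigl|\prod_l(\partial_t+\gamma_l)h\Bigr|\Bigr).\tag{8}$$
The constant $K$ does not depend on $A$ or $B$.

Take $\alpha_1,\dots,\alpha_d$ from Corollary 9(b), and take $t_{N,\varepsilon}$ so that this corollary and (6) apply for $t\ge t_{N,\varepsilon}$. Choose $\beta=\beta(\nu)\in[N-1,N]$ at distance at least $1/(2d+2)$ from every $\alpha_l(\nu)$. Apply (8) to $h=e^{\beta t}g_\nu^{(i)}$ with $\gamma_l=\alpha_l-\beta$.

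The first term on the right is $O(e^{(\beta+C_0)A})$ by (6). The second is $O(1)$ because $B$ is $N$-flat. The third is $O(1)$ by Corollary 9(b). Dividing by $e^{\beta t}$ gives the result. ∎

**Proposition 12.** *There is no flat sequence.*

*Proof.* Suppose $T$ is flat. After passing to a subsequence, each $L_j/T$ has a limit in $[0,\infty]$. Call $j$ *early* if this limit is less than $1$. Among all flat sequences for which these limits exist, choose one with the fewest early indices.

Given $N$, put $B=(1-2\varepsilon)T$. For every sufficiently small $\varepsilon>0$, $B$ is $N$-flat by Lemma 10. Moreover $L_j-t\ge\varepsilon t$ whenever $t\le B$ and $j$ is not early.

*Case 1: no index is early.* Apply Lemma 11 with the constant $A=t_{N,\varepsilon}$. It gives $|g_\nu(t)|\le K_Ne^{-(N-1)t}$ on $[A,B]$. For each fixed $t$ we have $g_\nu(t)\to g_0(t)$, and $B\to\infty$. Hence $g_0=O(e^{-(N-1)t})$. This holds for every $N$, which contradicts Lemma 5.

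*Case 2: some index is early.* Let $L$ be the largest of the early $L_j$. Then $L\to\infty$ and $\lim L/T<1$. Fix $\theta>0$ with $(1+2\theta)\lim L/T<1$, and put $A=(1+\theta)L$.

For small $\varepsilon$, the interval $[A,B]$ is $\varepsilon$-regular and contains $(1+2\theta)L$. Lemma 11 gives
$$g_\nu^{(i)}\bigl((1+2\theta)L\bigr)=O\bigl(e^{[C_0(1+\theta)-(N-1)\theta]L}\bigr).$$
Here $N$ is arbitrary, and neither $C_0$ nor $\theta$ depends on it. So $(1+2\theta)L$ is flat. This holds for every small $\theta>0$, so $L$ is flat by Lemma 10.

Pass to a subsequence on which all $L_j/L$ converge in $[0,\infty]$ and $L=L_{j_0}$ for one early index $j_0$. An index that is not early for $T$ is not early for $L$, since $L\le T$. The index $j_0$ is not early for $L$ either. So $L$ has fewer early indices than $T$, a contradiction. ∎

## 7. Proof of Theorem 4

There is an integer $d\ge1$ such that
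$$\|g_\nu\|_d(t)\ge e^{-dt}\qquad\text{for }|\nu|\le1/d,\ t\ge d.\tag{9}$$
Indeed, counterexamples for all large $d$ would form a flat sequence.

By Proposition 8, with any $\varepsilon$, there is a model $P$ with $g-P=O(e^{-(d+1)t})$. Put $P_i(\nu,t)=\partial_z^iP(\nu,t,0)$. By (7), there is $t_1\ge d$ such that, for small $\nu$,
$$|g_\nu^{(i)}(t)-P_i(\nu,t)|<\tfrac12e^{-dt}\qquad(t\ge t_1,\ 0\le i\le d).$$
Consider the sets
$$S_i(\nu)=\{t\ge t_1:\ |P_i(\nu,t)|\ge\tfrac12e^{-dt}\},\qquad 0\le i\le d.$$
By (9) they cover $[t_1,\infty)$. By (M1) and (T2), each is a union of at most $n$ intervals, possibly points, with $n$ independent of $\nu$.

The derivative $g_\nu^{(i)}$ does not vanish on $S_i(\nu)$. By Rolle's theorem, $g_\nu$ has at most $i$ zeros, counted with multiplicity, on each interval of $S_i(\nu)$. So it has at most $nd(d+1)/2$ zeros in $[t_1,\infty)$. The substitution $x=a_1(\nu)+e^{-t}$ preserves multiplicities.

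The remaining zeros of $G(\cdot,\nu)$ lie in the compact interval $I=[e^{-t_1},x_*]$. The function $G$ is analytic near $I\times\{0\}$, and $G(\cdot,0)\not\equiv0$. So $I$ is covered by finitely many intervals, on each of which some fixed derivative $\partial_x^iG(\cdot,\nu)$ has no zero for small $\nu$. Rolle's theorem bounds the zeros in $I$ as well.

This proves Theorem 4, and with it Theorem 1. ∎
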